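\documentclass{amsart}

\usepackage[a4paper, margin=2.8cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\Isoc}{\mathrm{Isoc}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\PC}{\mathcal{P}erf}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Spa}{\mathrm{Spa}}
\newcommand{\Spd}{\mathrm{Spd}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
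\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\hot}{\mathbin{\widehat{\otimes}}}
\DeclareMathOperator{\Tot}{Tot}

\begin{document}

\title{$F$-isocrystals as vector bundles on the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to a scheme $Z$ of characteristic $p$ a $v$-sheaf $Z^\natural$, and prove that vector bundles on the Fargues--Fontaine curve over $Z^\natural$ are equivalent to convergent $F$-isocrystals on $Z$. This holds for schemes of finite type over any field, for $F$-finite noetherian schemes and for perfect schemes. For the spectrum of an algebraically closed field it is Ansch\"utz's classification of vector bundles on the absolute curve. A variant with modulus yields the overconvergent $F$-isocrystals and, on a smooth variety, singles out those whose ramification is bounded by a given divisor. We deduce the corresponding result for $G$-bundles.
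\end{abstract}

\maketitle

\section{Introduction}

Fix a non-archimedean local field $E$ with uniformizer $\pi$ and residue field $\F_q$ of characteristic $p$. For $S$ in the category $\Perf_{\F_q}$ of perfectoid spaces over $\F_q$ we have the relative Fargues--Fontaine curve $X_{E,S}=Y_{E,S}/\varphi^\Z$, cf.\ \cite[Section II.1]{FS}. Vector bundles and perfect complexes on it form $v$-stacks $\Bun_\FF$ and $\PC_\FF$, which can be evaluated on any small $v$-sheaf.

Ansch\"utz \cite{An} proved that $\Bun_\FF(\Spd(k))$ is the category of isocrystals over $k$ if $k$ is an algebraically closed field, and asked for the value of $\Bun_\FF$ on other $v$-sheaves. His theorem has been extended to all perfect schemes by Pappas--Rapoport \cite{PR}, G\"uthge \cite{Gu} and Gleason--Ivanov--Zillinger \cite{GIZ}. These results see only the perfection of a scheme. In particular, they do not describe the $F$-isocrystals on a variety. For example, the slope filtration of the $F$-isocrystal of a versal family of ordinary elliptic curves splits over the perfection of the base, but not over the base.

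In this paper we remove the perfectness assumption. For an $\F_q$-scheme $Z$ let $Z^\natural$ be the $v$-sheafification of
\[
\Spa(R,R^+)\mapsto \varinjlim_{\varpi} Z(R^+/\varpi),
\]
where $\varpi$ runs through the pseudo-uniformizers of $R$. If $Z=\Spec(A)$ is perfect, then $Z^\natural=\Spd(A):=\Spd(A,A)$. Let $\Isoc_Z$ be the category of convergent $F$-isocrystals on $Z$ with coefficients in $E$, cf.\ Definition~\ref{def-isoc}. For perfect $Z$ this is the category used in \cite{An}. For a variety over a perfect field (and $E$ of characteristic $0$) it is the category of Berthelot and Ogus.

\begin{theorem}[cf.\ Theorem~\ref{thm-main}]\label{intro-1}
Assume that $Z$ is locally of the form $\Spec(P/I)$, where the $\F_q$-algebra $P$ has a $p$-basis and the ideal $I$ is finitely generated. Then there is a natural exact tensor equivalence
\[
\cE_Z(-)\colon \Isoc_Z\to \Bun_\FF(Z^\natural).
\]
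If the $p$-bases can be chosen finite, then it extends to an equivalence between perfect complexes of $F$-isocrystals on $Z$ and $\PC_\FF(Z^\natural)$.
\end{theorem}

The assumption holds for every scheme locally of finite type over any field, with arbitrary singularities. It holds with finite $p$-bases for schemes locally of finite presentation over a perfect ring, and for $F$-finite noetherian schemes by \cite[Remark 13.6]{Ga}. It cannot simply be dropped: the functor $\cE_Z(-)$ exists for every $Z$, but it need not be full, cf.\ Proposition~\ref{prop-counter}. We leave open the case of perfect complexes for infinite $p$-bases, and that of noetherian schemes without a presentation as above.

More generally, we prove Theorem~\ref{intro-1} for a $v$-sheaf $(Z,D)^\natural$ attached to $Z$ and a locally principal closed subscheme $D$. If $D=V(g)$, its points come from morphisms $\Spec(R^+/d\varpi)\to Z$ sending $g$ to $d$, where $d\in R^+\cap R^\times$. This gives access to overconvergence.

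\begin{theorem}[cf.\ Theorems~\ref{thm-dagger} and \ref{thm-ram}]\label{intro-2}
Let $E$ be of characteristic $0$, and let $Z$ be separated and of finite type over a perfect field containing $\F_q$.
\begin{enumerate}
\item The category $\varinjlim_n\Bun_\FF((Z,nD)^\natural)$ is equivalent to the category of $F$-isocrystals on $Z\setminus D$ overconvergent along $D$. Cohomology on the curve corresponds to the derived Frobenius invariants of rigid cohomology.
\item If $Z$ is smooth and $D=\sum m_iD_i$ is an effective divisor, then $\Bun_\FF((Z,D)^\natural)$ is the full subcategory of those objects whose highest non-logarithmic ramification break at the generic point of $D_i$ is at most $m_i$ for every $i$.
\end{enumerate}
\end{theorem}

Taking $Z$ proper in (1) gives all overconvergent $F$-isocrystals on an arbitrary variety. In (2) the divisor need not have normal crossings.

Let us indicate what is due to others. For perfect $Z$ we claim nothing new, and Proposition~\ref{prop-open} is essentially the classicality theorem of \cite{GIZ}, where perfect complexes are also considered. The passage from $F$-isocrystals on $R^\circ/\varpi$ to bundles on the curve is in \cite[Section 6]{Fa}. Descent of isocrystals from the perfection is an idea of Drinfeld \cite{Dr}, and we use the descent theorem of Drinfeld and Mathew \cite{Ma}. For $Z$ of finite type over $\F_q$, the sheaf $Z^\natural$ is the sheaf $Z^{\diamond/\circ}$ of Heuer \cite{He} and Gleason \cite{Gl}, which van Hoften--Sempliner \cite{HS} relate to Igusa stacks. For $D=\emptyset$ our definition of isocrystals is a variant of that by D'Addezio's convergent stack \cite{DA}, which he shows to be preperfectoid for $f$-semiperfect schemes. Qin \cite{Qi} realizes overconvergent $F$-isocrystals on the analytic de Rham stack of a Fargues--Fontaine curve, that is, as bundles with connection, whereas Theorem~\ref{intro-2} uses only the $v$-stack $\Bun_\FF$. Measuring ramification by the radius of a tube goes back to Abbes--Saito \cite{AS}, and for differential modules to Christol--Mebkhout, Kedlaya \cite{Ke} and Xiao \cite{Xi}.

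The paper is organized as follows. In Section~\ref{sec-jets} we construct $(Z,D)^\natural$ and the functor $\cE(-)$. Section~\ref{sec-semi} treats semiperfect rings, and Section~\ref{sec-main} contains the proof of Theorem~\ref{intro-1}. In Section~\ref{sec-dagger} we prove Theorem~\ref{intro-2}, and in Section~\ref{sec-G} we pass to $G$-bundles.

\section{The $v$-sheaf of a scheme with modulus}\label{sec-jets}

A \emph{pair} $(Z,D)$ consists of an $\F_q$-scheme $Z$ and a closed subscheme $D$, possibly empty, which is locally cut out by one equation. In this section we define the two categories attached to a pair and the functor between them. We write $\W=W_{\cO_E}$, and we suppress the usual cut-off cardinals.

We use two kinds of \emph{test rings} $T$. The \emph{flat} ones are the $\pi$-complete, $\pi$-torsion free $\cO_E$-algebras. The others are the rings $R^+$ for affinoid $\Spa(R,R^+)\in\Perf_{\F_q}$. In both cases $T$ carries the $\varpi$-adic topology for a non-zero divisor $\varpi$. An \emph{ideal of definition} is an open ideal $\fb$ some power of which lies in $(\varpi)$.

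\begin{definition}
A \emph{jet} of $(Z,D)$ over $T$ is an $\cO_E$-morphism $x\colon\Spec(T/\fa)\to Z$, with $\fa$ an open ideal, such that the ideal $\fd\supseteq\fa$ defining $x^{-1}(D)$ satisfies $\fa\subseteq\fd\fb$ for some ideal of definition $\fb$. We identify a jet with its restriction to $\Spec(T/\fd\fb)$ for every such $\fb$. We let $\cJ_{Z,D}(T)$ be the resulting set, and $(Z,D)^\natural$ the $v$-sheafification of $\Spa(R,R^+)\mapsto\cJ_{Z,D}(R^+)$.
\end{definition}

The ideal $\fd$ depends only on the class of $x$. As the ideals of definition form a directed set, two jets are identified if and only if they have the same $\fd$ and agree modulo some $\fd\fb$. For $D=\emptyset$ we have $\fd=T$, so $(Z,\emptyset)^\natural=Z^\natural$. Jets are functorial for morphisms $h\colon Z'\to Z$ with $h^{-1}(D)\subseteq D'$.

Assume that $x$ lands in an affine open on which $D=V(g)$, and let $d\in T$ lift $x^*g$. Then $\fd=(d)+\fd\fb^n$ for all $n$. If $\varpi^N\in\fd$, this gives $\varpi^N\in(d,\varpi^{N+1})$, hence $\varpi^N\in(d)$ and $\fd=(d)$. Thus $\fd$ is locally principal. Over the rings $R^+$ we will only use jets with $\fd$ principal, which does not change the sheafification.

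For $e\geq1$ let $\cJ^e_{Z,D}(T)$ be the set of jets with $\pi\in\fd^e\fb$ for some ideal of definition $\fb$. This is no condition if $e=1$ or $T=R^+$. Composition with the $q$-th power map $T/\fa\to T/(\pi,a^q: a\in\fa)$ replaces $\fd$ by $\fd^q$, and defines
\[
\varphi\colon\cJ^{qe}_{Z,D}\to\cJ^e_{Z,D}.
\]
For $D=\emptyset$ this is the map induced by the $q$-Frobenius of $Z$.

\begin{definition}\label{def-isoc}
We set
\[
\cP^e(Z,D):=\varprojlim_{T\text{ flat},\ x\in\cJ^e_{Z,D}(T)}\PC(T[1/\pi]),
\]
and let $\cP^{e,\varphi}(Z,D)$ be the equalizer of $\varphi^*$ and the restriction $\cP^e(Z,D)\to\cP^{qe}(Z,D)$. Replacing perfect complexes by finite projective modules gives $\cV^e(Z,D)$ and $\cV^{e,\varphi}(Z,D)$. We put
\[
\Isoc_{Z,D}:=\cV^{1,\varphi}(Z,D),\qquad \Isoc_Z:=\Isoc_{Z,\emptyset},
\]
and call the objects of $\cP^{1,\varphi}(Z,D)$ perfect complexes of $F$-isocrystals.
\end{definition}

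For $D=\emptyset$ this is the usual definition by enlargements, without finiteness conditions on them. If $Z=\Spec(A)$ is perfect, then $\cJ_{Z,\emptyset}(T)$ is the set of $\cO_E$-algebra maps $\W(A)\to T$. Hence $\Isoc_Z$ is then the category of $\varphi$-modules over $\W(A)[1/\pi]$.

We will use the following results. Each holds for perfect complexes and for vector bundles.
\begin{enumerate}
\item[(D1)] The functor $T\mapsto\PC(T[1/\pi])$ on flat test rings satisfies descent for maps which are faithfully flat modulo $\pi$, cf.\ \cite[Theorem 7.8]{Ma}.
\item[(D2)] On a sheafy Tate affinoid, the functor $U\mapsto \PC(\cO(U))$ on rational subsets is a sheaf, cf.\ \cite[Theorem 1.4]{And}, \cite[Theorem 2.7.7]{KL}.
\item[(D3)] Perfect complexes on perfectoid spaces satisfy $v$-descent, cf.\ \cite[Theorem 2.1]{ALB}, \cite[Lemma 17.1.8]{SW}.
\end{enumerate}
Let $K$ be the completion of $E(\pi^{1/p^\infty})$. We call an affinoid $Q$ over $E$ \emph{preperfectoid} if $Q_K$ is affinoid perfectoid. Then $Q$ is sheafy and uniform, so $\cO^+(Q)$ is a flat test ring. The spaces $Y_{E,S}$ are locally preperfectoid.

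Let $S=\Spa(R,R^+)$ and $x\in\cJ_{Z,D}(R^+)$. We may assume that $\fd=(d)$ and $\fa=(d\varpi)$. Let $Y^e_S\subseteq Y_{E,S}$ be the open subset where $\pi/[d]^e$ is topologically nilpotent. For each preperfectoid $Q\to Y^e_S$ the map $\W(R^+)\to\cO^+(Q)$ induces
\[
R^+/d\varpi\to\cO^+(Q)/(\pi,[d\varpi]),
\]
and hence a jet $x_Q\in\cJ^e_{Z,D}(\cO^+(Q))$ with ideal $\fd=([d])$. Evaluation on the $x_Q$ defines, by (D2), a functor
\[
c^e\colon\cP^e(Z,D)\to\cP^e_Y(Z,D):=\varprojlim_{(S,x)}\PC(Y^e_S),
\]
which is natural in $(Z,D)$. It restricts to a functor $\cV^e(Z,D)\to\cV^e_Y(Z,D)$ on vector bundles.

The Frobenius of $Y_{E,S}$ maps the open subset $Y^{qe}_S\subseteq Y_S^e$ isomorphically onto $Y^e_S$, and the $\varphi^i(Y^e_S)$ exhaust $Y_{E,S}$. A $\varphi$-equivariant object therefore extends uniquely from each $\varphi^i(Y^e_S)$ to the next. So $\PC(X_{E,S})$ is the equalizer of $\varphi^*$ and the restriction $\PC(Y^e_S)\to\PC(Y^{qe}_S)$. Since $\varphi([r])=[r]^q$, the functors $c^e$ and $c^{qe}$ intertwine the two Frobenii. Passing to equalizers we obtain
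\[
\cE^e_{Z,D}(-)\colon\cP^{e,\varphi}(Z,D)\to\varprojlim_{(S,x)}\PC(X_{E,S})=\PC_\FF((Z,D)^\natural).
\]
These functors are compatible with increasing $e$, and we omit $e$ if $e=1$. For perfect $Z$ and $D=\emptyset$ we get the functor of \cite{An}.

\begin{lemma}\label{lem-local}
The source and the target of $\cE^e_{Z,D}(-)$ satisfy Zariski descent on $Z$.
\end{lemma}
\begin{proof}
Open subschemes of $Z$ define subpresheaves of $\cJ_{Z,D}$, compatibly with intersections. Given an open cover of $Z$ and a jet $x$ over $T$, there are $h_1,\dots,h_n\in T$ generating the unit ideal such that $x$ maps each $\Spec((T/\fa)[1/h_i])$ into one member of the cover. If $T$ is flat, we conclude by applying (D1) to the completions of the $T[1/h_i]$. If $T=R^+$, we use the cover of $\Spa(R,R^+)$ by the rational subsets $\{|h_i|=1\}$.
\end{proof}

\section{Vector bundles for semiperfect rings}\label{sec-semi}

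Let $A$ be a perfect $\F_q$-algebra. In this section we show that $c^e$ is an equivalence for quotients of $A$ by finitely generated ideals.

The affinoid $Y_A:=\Spa(\W(A)[1/\pi],\W(A))$ is preperfectoid, with associated diamond $\Spd(A)\times\Spd(E)$. Each affinoid perfectoid $S\to\Spd(A)$ gives a morphism $Y_{E,S}\to Y_A$. We write $U_S$ for the preimage of an open subset $U\subseteq Y_A$. We include a proof of the following form of the classicality theorem of \cite{GIZ}.

\begin{proposition}\label{prop-open}
For every open $U\subseteq Y_A$ the functor $\PC(U)\to\varprojlim_{S\to\Spd(A)}\PC(U_S)$ is an equivalence. The same holds for vector bundles.
\end{proposition}
\begin{proof}
Both sides are sheaves in $U$, so we may assume that $U$ is rational. Let $F_m$ be the $(m+1)$-fold completed tensor power of $K$ over $E$. For a locally preperfectoid space $V$ put
\[
\cC_m(V):=\varprojlim_{Q\to V}\PC(\cO(Q)\hot_EF_m),
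\]
with $Q$ running through the preperfectoid affinoids over $V$. By (D2), and by (D1) for the maps $\cO^+(Q)\to\cO^+(Q)\hot_{\cO_E}\cO_K$, we have $\PC(V)=\Tot\cC_\bullet(V)$. It is therefore enough to show that
\[
\cC_m(U)\to\varprojlim_S\cC_m(U_S)
\]
is an equivalence for $m=0$ and fully faithful for all $m$.

As $v$-sheaves $U_{S,K}=U_K\times_{\Spd(A)}S$, so $U_K$ is the colimit of the perfectoid spaces $U_{S,K}$. Since $\cC_0(V)=\PC(V_K)$, the case $m=0$ follows from (D3).

The category $\cC_m(U)=\PC(\cO(U)\hot_E F_m)$ is generated by its unit under shifts, cones and retracts. So for full faithfulness we only have to compare endomorphisms of the units. In $\cC_m(V)$ these are $R\Gamma(V_K,\cO\hot_KF_m)$. As $F_m$ has an orthonormal basis over $K$, we have $\cO\hot_KF_m\cong(\bigoplus\cO^+)^\wedge_\pi[1/\pi]$. On affinoid perfectoid spaces this is a $v$-sheaf without higher cohomology, by almost acyclicity of $\cO^+$, cf.\ \cite[Proposition 8.8]{Sch}. Its cohomology thus turns $U_K=\varinjlim U_{S,K}$ into a limit, as desired. The same proof works for vector bundles.
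\end{proof}

Let $Z=\Spec(A/I)$ and $D=V(g)$ with $g\in A$. A map $A\to T/\fa$, with $\fa$ an ideal of definition, lifts uniquely to $\W(A)\to T$. Hence
\begin{equation}\label{eq-semi}
\cJ^e_{Z,D}(T)=\left\{y\colon\W(A)\to T\ \middle|\ \begin{array}{l}d:=y([g])\text{ generates an open ideal, and}\\ y([I])\subseteq d\fb,\ \pi\in d^e\fb\text{ for some }\fb\end{array}\right\}.
\end{equation}
The condition on $I$ can be checked on generators.

Assume now that $I=(f_1,\dots,f_r)$, and let $h$ run through the elements $[f_i]/[g]$ and $\pi/[g]^e$. For $N\geq1$ let $T_N$ be the $\pi$-completion of the $\W(A)$-subalgebra of $\W(A)[1/\pi[g]]$ generated by all $h$ and $h^N/\pi$. By \eqref{eq-semi},
\begin{equation}\label{eq-ind}
\cJ^e_{Z,D}(T)=\varinjlim_N\mathrm{Hom}_{\cO_E}(T_N,T)\qquad\text{for flat }T.
\end{equation}
Moreover, $T_N[1/\pi]=\cO(U_N)$ for the rational subset $U_N\subseteq Y_A$ defined by the inequalities $|h|^N\leq|\pi|$.

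\begin{proposition}\label{prop-semi}
For $Z=\Spec(A/(f_1,\dots,f_r))$ and $D=V(g)$ the functor $c^e$ is an equivalence, for perfect complexes and for vector bundles.
\end{proposition}
\begin{proof}
Let $U=\bigcup_NU_N$ be the locus where all $h$ are topologically nilpotent. By \eqref{eq-ind} and (D2) we have $\cP^e(Z,D)=\PC(U)$. For $S\to\Spd(A)$ let $S'\subseteq S$ be the open subset where $g$ is invertible and all $f_i/g$ are topologically nilpotent. Then $U_S=Y^e_{S'}$. By \eqref{eq-semi}, a jet over $S$ is a morphism $S\to\Spd(A)$ with $S'=S$. The restriction $\varprojlim_{S\to\Spd(A)}\PC(U_S)\to\cP^e_Y(Z,D)$ is therefore an equivalence, with inverse given by gluing over the affinoid opens of $S'$. Now apply Proposition~\ref{prop-open}.
\end{proof}

\section{Convergent $F$-isocrystals}\label{sec-main}

In this section we prove Theorem~\ref{intro-1}. Recall that a family $(t_j)_{j\in J}$ in an $\F_q$-algebra $P$ is a \emph{$p$-basis} if every element of $P$ is uniquely a finite sum $\sum_\alpha c_\alpha^pt^\alpha$ with $0\leq\alpha_j<p$. The perfection of $P$ is then $A=P\otimes_{\F_q[t]}\F_q[t^{1/p^\infty}]$.

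We first consider the case
\[
Z=\Spec(P/(f_1,\dots,f_r)),\qquad D=V(g).
\]
Let $Z_\bullet$ be the \v{C}ech nerve of $Z_0:=\Spec(A/(f_1,\dots,f_r))\to Z$. We denote the pullback of $D$ to $Z_m$ again by $D$. Explicitly,
\begin{equation}\label{eq-nerve}
Z_m=\Spec\big(A[u^{1/p^\infty}]/(f,u)\big),
\end{equation}
with variables $u=(u_{j,a})_{j\in J,\,1\leq a\leq m}$. Here $u_{j,a}^{1/p^n}$ is the difference of the $a$-th and the $0$-th copy of $t_j^{1/p^n}$.

\begin{lemma}\label{lem-nerve}
We have $\cP^e(Z,D)=\Tot\cP^e(Z_\bullet,D)$ and $\cP^e_Y(Z,D)=\Tot\cP^e_Y(Z_\bullet,D)$. The same holds for vector bundles.
\end{lemma}
\begin{proof}
Filtered colimits commute with fiber products, so $\cJ^e_{Z_\bullet,D}$ is the \v{C}ech nerve of $\cJ^e_{Z_0,D}\to\cJ^e_{Z,D}$. Let $x$ be a jet of $(Z,D)$ over $T$, and let $b_j\in T$ lift $x^*t_j$. A choice of compatible $p$-power roots of the $b_j$ lifts $x$ to $Z_0$. If $T=R^+$, such roots exist in $T$. If $T$ is flat, they exist in the completion of $T\otimes_{\cO_E[t]}\cO_E[t^{1/p^\infty}]$, where $t_j\mapsto b_j$. This is a cover as in (D1).
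\end{proof}

If $J$ is finite, Proposition~\ref{prop-semi} applies to every $Z_m$, and hence $c^e$ is an equivalence for $(Z,D)$. If $J$ is infinite, it only applies to $Z_0$, and we need another argument.

\begin{lemma}\label{lem-infinite}
For arbitrary $J$ the functor $c^e\colon\cV^e(Z,D)\to\cV^e_Y(Z,D)$ is an equivalence.
\end{lemma}
\begin{proof}
Write $\cJ_m:=\cJ^e_{Z_m,D}$, and let $T_N$ and $U_N$ be attached to $Z_0$ as in Section~\ref{sec-semi}. We let $N$ run through the powers of $p$. By Lemma~\ref{lem-nerve} and Proposition~\ref{prop-semi}, an object on either side is some $M\in\cV^e(Z_0,D)$ together with a descent datum. We compare descent data by evaluating them on \emph{perfectoid points}, that is, on elements of $\cJ_m(C^+)$ with $\Spa(C,C^+)$ affinoid perfectoid over $K$.

By \eqref{eq-semi}, a perfectoid point tilts to a jet over $S=\Spa(C^\flat,C^{\flat+})$, and it is recovered from this jet through the canonical map $\Spa(C,C^+)\to Y^e_S$. A descent datum on the side of $\cV^e_Y$ therefore yields isomorphisms
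\[
\vartheta(y,y')\colon M(y)\to M(y'),\qquad(y,y')\in\cJ_1(C^+),
\]
which are natural in $C$ and satisfy the cocycle condition. Equalities between morphisms in $\cV^e_Y(Z_m,D)$ can be tested on perfectoid points, since $\cO(Q)\to\cO(Q_K)$ is injective for preperfectoid $Q\subseteq Y^e_S$.

The same is true in $\cV^e(Z_m,D)$. Indeed, on flat rings $\cJ_m=\varinjlim_N\mathrm{Hom}(T_{m,N},-)$. Here $T_{m,N}$ is the completion of the $T_N[[u]^{1/p^\infty}]$-algebra obtained by adjoining the elements $[u_{j,a}]/[g]$, and all $N$-fold products of these divided by $\pi$. It is topologically free over $T_N$ with basis
\begin{equation}\label{eq-basis}
[u]^\alpha\,[g]^{-n}\,\pi^{-\lfloor n/N\rfloor},\qquad n=\textstyle\sum_{j,a}\lfloor\alpha_{j,a}\rfloor.
\end{equation}
Consider the perfectoid algebra $C_{m,N}:=\cO(U_{N,K})\langle w_{j,a}^{1/p^\infty}\rangle$, and the map
\[
T_{m,N}\to C_{m,N}^+,\qquad[u_{j,a}]^\beta\mapsto([g]\pi^{1/N}w_{j,a})^\beta.
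\]
It is injective by \eqref{eq-basis}, and every perfectoid point factors through it for some $N$.

It follows that $c^e$ is fully faithful. Let now $\vartheta$ come from a descent datum on the side of $\cV^e_Y$. Fix $N$, and let $(y,y')\in\cJ_1(T_{1,N})$ be the universal point. We claim that $\vartheta(y,y')$, which is a priori defined over $C_{1,N}$, is defined over $T_{1,N}[1/\pi]$. This will finish the proof, as all identities required of a descent datum can be tested on perfectoid points.

Write $u_j=u_{j,1}$ and $w_j=w_{j,1}$. For finite $H\subseteq J$ let $(y,y_H)\in\cJ_1(T_{1,N})$ be obtained from $(y,y')$ by setting $u_j$ and its roots equal to $0$ for $j\notin H$. The jets $y'$ and $y_H$ are all defined modulo one ideal $[g]\fb$. Hence they factor through $T_{N'}$ for one $N'\geq N$. Choose $N''\geq N'$ such that both projections of the universal point over $T_{1,N'}$ factor through $T_{N''}$, and write $M(T_{N''})$ as the image of an idempotent matrix $\epsilon$. We view $\vartheta(z,z')$ as a matrix satisfying $\vartheta(z,z')=\epsilon(z')\vartheta(z,z')\epsilon(z)$. In particular $\vartheta(z,z)=\epsilon(z)$.

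Let $T^{(j)}\subseteq T_{1,N'}$ be the subring in which only the variable $u_j$ occurs. Restrict $\vartheta$ to the locus where all other variables vanish. By Proposition~\ref{prop-semi} for $A[u_j^{1/p^\infty}]/(f,u_j)$, this restriction is a matrix $\vartheta_j$ over $T^{(j)}[1/\pi]$. Every element of $C_{1,N'}$ is a limit of elements involving only finitely many $w_j$. Therefore $\vartheta_j-\epsilon\to0$ over $C_{1,N'}$ as $j$ leaves the finite subsets of $J$. In one variable, the basis element \eqref{eq-basis} is sent to
\[
[g]^{\alpha-\lfloor\alpha\rfloor}\,\pi^{\alpha/N'-\lfloor\alpha/N'\rfloor}\,w_j^\alpha,
\]
and the coefficient divides $\pi^2$. As $T_{N'}[1/\pi]\to\cO(U_{N',K})$ is a topological embedding, we conclude that $\vartheta_j-\epsilon$ has entries in $\pi^{n_j}T^{(j)}$ for integers $n_j\to\infty$.

For $j\notin H$ the point $(y_H,y_{H\cup\{j\}})$ of $\cJ_1$ has $j$-th coordinate $u_j$, and its other coordinates vanish. So it is given by a map $T^{(j)}\to T_{1,N}$. The cocycle condition now yields
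\[
\vartheta(y,y_{H\cup\{j\}})=(1+\pi^{n_j}B_{H,j})\,\vartheta(y,y_H)
\]
for a matrix $B_{H,j}$ over $T_{1,N}$. Hence all $\vartheta(y,y_H)$ are defined over $T_{1,N}[1/\pi]$, and they converge there as $H$ grows. Over $C_{1,N}$ they converge to $\vartheta(y,y')$, because they arise from it by setting $w_j=0$ for $j\notin H$. This proves the claim.
\end{proof}

We call a sequence in $\Isoc_{Z,D}$ exact if it is exact on every jet over a flat test ring.

\begin{theorem}\label{thm-main}
Let $(Z,D)$ be a pair such that $Z$ is locally of the form $\Spec(P/I)$, with $P$ having a $p$-basis and $I$ finitely generated. For every $e\geq1$ the functor
\[
\cE^e_{Z,D}(-)\colon\cV^{e,\varphi}(Z,D)\to\Bun_\FF((Z,D)^\natural)
\]
is a tensor equivalence. For $e=1$ we get an equivalence $\Isoc_{Z,D}\cong\Bun_\FF((Z,D)^\natural)$ which preserves and reflects exact sequences. If the $p$-bases can be chosen finite, then $\cP^{e,\varphi}(Z,D)\to\PC_\FF((Z,D)^\natural)$ is an equivalence as well.
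\end{theorem}
\begin{proof}
A $p$-basis of $P$ is one of every localization of $P$. By Lemma~\ref{lem-local} we may thus assume that $Z=\Spec(P/I)$ and $D=V(g)$. Then $c^e$ and $c^{qe}$ are equivalences on vector bundles by Lemma~\ref{lem-infinite}. For a finite $p$-basis they are equivalences on perfect complexes by \eqref{eq-nerve}, Lemma~\ref{lem-nerve} and Proposition~\ref{prop-semi}. Passing to equalizers gives the equivalences.

The functor $\cE_{Z,D}(-)$ is exact and monoidal by construction. Conversely, view a short sequence in $\Isoc_{Z,D}$ as a perfect complex, and assume that its image is acyclic. Then its pullback to $Z_0$ is acyclic by Proposition~\ref{prop-semi}. By Lemma~\ref{lem-nerve} it is acyclic itself.
\end{proof}

We finish this section by showing that some finiteness assumption is needed.

\begin{proposition}\label{prop-counter}
Let $A=\F_q[x_i^{1/p^\infty}: i\geq1]$ and $Z=\Spec(A/(x_1,x_2,\dots))$. Then the functor $\Isoc_Z\to\Bun_\FF(Z^\natural)$ is not full.
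\end{proposition}
\begin{proof}
For $n\geq1$ put $\mu_n=(x_1x_2\cdots x_{nq^n})^{1/q^n}$. By \eqref{eq-semi}, a jet over $R^+$ is a map $A\to R^+$ sending all $x_i$ into one ideal $(\varpi)$. It sends $\mu_n$ into $(\varpi^n)$. Hence
\[
s=\sum_{n\geq1}\sum_{i\in\Z}\pi^{-i}[\mu_n^{q^i}]
\]
converges on $Y_{E,S}$. As $\varphi(s)=\pi s$, it defines a morphism $\cO\to\cO(1)$ in $\Bun_\FF(Z^\natural)$. Both bundles come from constant isocrystals.

The completion $T$ of $\W(A)[[x_i]/\pi:i\geq1]$ carries a tautological jet. It is topologically free over $\cO_E$ on the elements $[x]^\alpha/\pi^{\sum\lfloor\alpha_i\rfloor}$, and the $[\mu_n]$ are among these. If $s$ came from $\Isoc_Z$, evaluation would give an element $s_0\in T[1/\pi]$. Comparing $s_0$ and $s$ at the perfectoid point
\[
T\to\cO_K\langle w_i^{1/p^\infty}:i\geq1\rangle,\qquad[x_i]^\beta\mapsto(\pi w_i)^\beta,
\]
shows that the coefficient of $[\mu_n]$ in $s_0$ is $1$ for every $n$. But the coefficients of $s_0$ tend to $0$.
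\end{proof}

\section{Overconvergent $F$-isocrystals}\label{sec-dagger}

Let $E$ be of characteristic $0$, let $k$ be a perfect field over $\F_q$, and set $L:=\W(k)[1/\pi]$. Let $(Z,D)$ be a pair with $Z$ separated and of finite type over $k$, and put $Z^\circ:=Z\setminus D$. In this section we compare $\Isoc_{Z,D}$ with Berthelot's category $\Isoc^\dagger(Z^\circ,Z)$ of $F$-isocrystals on $Z^\circ/L$ overconvergent along $D$, for the $q$-Frobenius, cf.\ \cite[Section 2.3]{Be}.

Assume that $Z$ is closed in $\Spf(\widetilde P)$ for a smooth formal $\cO_L$-algebra $\widetilde P$, and that $D=V(g)$ with $g\in\widetilde P$. Let $\widetilde P_m$ be the $(m+1)$-fold completed tensor power of $\widetilde P$ over $\cO_L$. Let $I_m\subseteq\widetilde P_m$ be the ideal of $Z$, which contains $\pi$, and let $]Z[_m$ be the tube of $Z$ in the generic fiber. We view $g$ in the first factor. Let $V^e_m\subseteq\,]Z[_m$ be the open subset where $\pi/g^e$ and the elements of $I_m/g$ are topologically nilpotent.

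\begin{lemma}\label{lem-tube}
We have $\cP^e(Z,D)=\Tot\PC(V^e_\bullet)$, and similarly for vector bundles. A Frobenius lift on $\widetilde P$ induces a morphism $V^{qe}_\bullet\to V^e_\bullet$, which computes $\varphi^*$.
\end{lemma}
\begin{proof}
For flat $T$ let $F_m(T)$ be the set of $\cO_E$-algebra maps $y\colon\widetilde P_m\to T$ with $y(I_m)\subseteq y(g)\fb$ and $\pi\in y(g)^e\fb$ for some $\fb$. A jet over $T$ determines a map $\cO_L\to T$, as $k$ is perfect, and it lifts to $\widetilde P$ by smoothness. So $F_0\to\cJ^e_{Z,D}$ is surjective, and its \v{C}ech nerve is $F_\bullet$. As in \eqref{eq-ind}, the functor $F_m$ is ind-represented by rings of definition of affinoids exhausting $V^e_m$. This gives the first claim. The second holds because a Frobenius lift is the $q$-th power map modulo $\pi$.
\end{proof}

Each $V^1_m$ is a strict neighborhood of the tube of $Z^\circ$ in $]Z[_m$. Indeed, it contains the locus $|I_m|\leq\eta$, $|g|\geq\lambda$ whenever $\eta<\lambda<1$. Lemma~\ref{lem-tube} is functorial in the embedding. We thus get, also for non-affine $Z$, a functor
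\[
\Isoc_{Z,D}\to\Isoc^\dagger(Z^\circ,Z),\qquad M\mapsto j^\dagger M.
\]
For $D=\emptyset$ we have $V^1_m=\,]Z[_m$, so $\Isoc_Z$ is the usual category of convergent $F$-isocrystals. We write $nD$ for the subscheme defined by the $n$-th power of the ideal of $D$.

\begin{theorem}\label{thm-dagger}
The functors $\cE(-)$ and $j^\dagger$ induce equivalences
\[
\varinjlim_n\Bun_\FF((Z,nD)^\natural)\ \cong\ \varinjlim_n\Isoc_{Z,nD}\ \cong\ \Isoc^\dagger(Z^\circ,Z).
\]
For $M\in\Isoc_{Z,n_0D}$ the complex $\varinjlim_{n\geq n_0}R\mathrm{Hom}_{\PC_\FF((Z,nD)^\natural)}(\cO,\cE(M))$ is the fiber of $\varphi-1$ on $R\Gamma_{\mathrm{rig}}((Z^\circ,Z)/L,j^\dagger M)$.
\end{theorem}
\begin{proof}
The first equivalence is Theorem~\ref{thm-main}. Using a finite affine cover we may assume that $\widetilde P=\cO_L\langle t_1,\dots,t_l\rangle$ with $\varphi(t_j)=t_j^q$, and that $D=V(g)$. Let $V_\bullet(n)$ be the simplicial space $V^1_\bullet$ for the pair $(Z,nD)$. For rational numbers $0<s<r\leq1$ consider the simplicial affinoid
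\[
B_\bullet(r,s):=\{\,|I_\bullet|\leq|\pi|^r,\ |g|\geq|\pi|^s\,\}\subseteq\,]Z[_\bullet.
\]
Since $\varphi(h)\equiv h^q$ modulo $\pi$ for $h\in\widetilde P_m$, we have $\varphi^{-1}B_\bullet(r,s)=B_\bullet(r/q,s/q)$.

For a simplicial open $\Omega\subseteq\,]Z[_\bullet$ let $\Vect(\Omega)$ be the category of descent data of vector bundles. If $\varphi^{-1}\Omega\subseteq\Omega$, let $\Vect^\varphi(\Omega)$ be the category of $M\in\Vect(\Omega)$ with an isomorphism $\varphi^*M\cong M$ over $\varphi^{-1}\Omega$. Lemma~\ref{lem-tube} says that $\Isoc_{Z,nD}=\Vect^\varphi(V_\bullet(n))$.

Put $B^i:=B_\bullet(q^{-i},q^{-i}s)=\varphi^{-i}(B^0)$ and $\Omega_s:=\bigcup_{i\geq0}B^i$. If $ns<1$, then $\Omega_s\subseteq V_\bullet(n)$. If $ns\geq q$, then $V_\bullet(n)\subseteq\Omega_s$. To see the latter, take a point of $V_m(n)$ and the least $i\geq0$ with $|I_m|\leq|\pi|^{q^{-i}}$ at this point. Then $|g|^n\geq|I_m|\geq|\pi|^{q^{1-i}}$, so the point lies in $B^i$. Hence
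\[
\varinjlim_n\Isoc_{Z,nD}=\varinjlim_{s\to0}\Vect^\varphi(\Omega_s).
\]

We have $B^i\cap B^j\subseteq B^{j-1}$ for $i<j$. So an object of $\Vect^\varphi(\Omega_s)$ consists of objects $M_i\in\Vect(B^i)$, gluing isomorphisms $\gamma_i$ over $B^i\cap B^{i+1}$, and isomorphisms $\varphi^*M_i\cong M_{i+1}$ carrying $\varphi^*\gamma_i$ to $\gamma_{i+1}$. Such data are equivalent to $M_0$ together with an isomorphism $\varphi^*M_0\cong M_0$ over $B^0\cap B^1=B_\bullet(1,s/q)$. Set
\[
\cC_i:=\varinjlim_{s\to0}\Vect(B_\bullet(q^{-i},s)).
\]
Let $\cC_i^\varphi$ be the category of fixed points of the composite of $\varphi^*\colon\cC_i\to\cC_{i+1}$ with the restriction $\cC_{i+1}\to\cC_i$. We have shown that $\varinjlim_n\Isoc_{Z,nD}=\cC_0^\varphi$.

An overconvergent isocrystal is a descent datum of coherent $j^\dagger\cO$-modules on $]Z[_\bullet$, and these modules are locally free. The tubes are exhausted by the affinoids $\{|I_\bullet|\leq|\pi|^{q^{-i}}\}$, on which such descent data form the category $\cC_i$, cf.\ \cite[Sections 2.1, 2.2]{Be}. Thus $\Isoc^\dagger(Z^\circ,Z)=\varprojlim_i\cC_i^\varphi$. Each restriction $\cC^\varphi_{i+1}\to\cC^\varphi_i$ is an equivalence, with inverse $\varphi^*$. This proves the second equivalence.

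By Theorem~\ref{thm-main} for perfect complexes, the $n$-th term of the colimit in the last statement is the fiber of
\[
\varphi-1\colon R\Gamma(V_\bullet(n),M)\to R\Gamma(\varphi^{-1}V_\bullet(n),M).
\]
The steps above used only cofinality, gluing, and the commutation of filtered colimits with totalizations. They apply equally to the complexes $R\Gamma(-,M)$, which lie in degrees $\geq0$. So the colimit is the fiber of $\varphi-1$ on $\Tot R\Gamma(]Z[_\bullet,j^\dagger M)$. This totalization is rigid cohomology by the usual \v{C}ech--Alexander argument, cf.\ \cite[Section 2]{BdJ}. Namely, the de Rham complex of $j^\dagger M$ on each $]Z[_m$ computes rigid cohomology, compatibly in $m$, and for $i>0$ the cosimplicial object $R\Gamma(]Z[_\bullet,j^\dagger M\otimes\Omega^i)$ is contractible.
\end{proof}

Assume now that $Z$ is smooth and that $D=\sum m_iD_i$ is an effective divisor, with distinct prime divisors $D_i$ and $m_i\geq1$. Locally we can choose $\widetilde P$ formally \'etale over $\cO_L\langle t_1,\dots,t_l\rangle$, with $P=\widetilde P/\pi$ a domain and $Z=\Spec(P)$. We can also arrange that $D_i=V(g_i)$ with $g_i\in\widetilde P$, and we take $g=\prod g_i^{m_i}$. The coordinates $\xi_j=1\otimes t_j-t_j\otimes1$ identify $]Z[_1$ with the open unit polydisc over $]Z[_0$, and $V^e_1$ with the open polydisc of radius $|g|$ over $V^e_0$.

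An object $M\in\Isoc^\dagger(Z^\circ,Z)$ gives, for $N\gg0$, a vector bundle with integrable connection on the affinoid $B_N:=\{|g|^N\geq|\pi|\}\subseteq\,]Z[_0$. Its stratification is given by the Taylor series
\begin{equation}\label{eq-taylor}
v\mapsto\sum_\alpha\frac{\partial^\alpha(v)}{\alpha!}\,\xi^\alpha.
\end{equation}
Morphisms are the horizontal, Frobenius equivariant maps over $B_N$ for $N\gg0$, cf.\ \cite[Section 2.2]{Be}. For $\rho<1$ close to $1$ let $z_{i,\rho}$ be the $\rho$-Gauss point over the generic point of $D_i$. It is given by the monomial valuation with $|g_i|=\rho$ on the two-dimensional regular local ring $\widetilde P_{(\pi,g_i)}$.

\begin{definition}
We say that $M$ has \emph{ramification bounded by $D$} if, for all $i$ and all $\rho<1$ close enough to $1$, the series \eqref{eq-taylor} converge at $z_{i,\rho}$ for $|\xi|<\rho^{m_i}$.
\end{definition}

In the language of \cite{Ke}, \cite{Xi}, this says that the highest non-logarithmic differential break of $M$ along $D_i$ is at most $m_i$. On a curve it says that the $p$-adic slopes of $M$ at $D_i$ are at most $m_i-1$. The next theorem shows in particular that the condition is independent of the choices.

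\begin{theorem}\label{thm-ram}
Let $Z$ be smooth over $k$, and let $D$ be an effective divisor. Then
\[
\Bun_\FF((Z,D)^\natural)\cong\Isoc_{Z,D}\to\Isoc^\dagger(Z^\circ,Z)
\]
is fully faithful. Its essential image consists of the objects with ramification bounded by $D$.
\end{theorem}
\begin{proof}
The statement is local on $Z$, so we use the coordinates above. By Theorem~\ref{thm-main} the restrictions $\Isoc_{Z,D}\to\cV^{e,\varphi}(Z,D)$ are equivalences. Hence $\Isoc_{Z,D}=\varinjlim_e\cV^{e,\varphi}(Z,D)$. The systems $(V^e_0)_e$ and $(B_N)_N$ are cofinal in each other. Functions on $V^e_m$ are determined by their expansions in the $\xi$'s. So a descent datum over $V^e_1$ is the same as an integrable connection over $V^e_0$ whose series \eqref{eq-taylor} converge for $|\xi|<|g|$, and morphisms of descent data are the horizontal maps.

By Lemma~\ref{lem-tube}, the functor is thus fully faithful. Moreover, $M$ lies in its essential image if and only if the series \eqref{eq-taylor} converge for $|\xi|<|g|$ over $B_N$, for some $N\gg0$. As $|g(z_{i,\rho})|=\rho^{m_i}$, such an $M$ has ramification bounded by $D$.

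Conversely, let $M$ have ramification bounded by $D$. We have $\cO(B_N)=T[1/\pi]$ for the flat test ring
\[
T=\widetilde P\langle u\rangle/(g^Nu-\pi).
\]
The ring $T/\pi=P[u]/(g^Nu)$ has no embedded primes, and its minimal primes are $(u)$ and the $(g_i)$. The localizations of $T$ at these primes are discrete valuation rings, with uniformizers $u$ and $g_i$. Since there are no embedded primes, an element of $T[1/\pi]$ which lies in all these localizations lies in $T$. So the topology of $\cO(B_N)$, and of each finite projective module over it, is defined by these finitely many valuations.

The first valuation is the Gauss point of $\widetilde P$. It lies in the tube of $Z^\circ$, where \eqref{eq-taylor} converges for $|\xi|<1$. For the valuation attached to $g_i$, the element $\pi/g_i^{Nm_i}$ is a unit whose residue is transcendental over $k(D_i)$. This valuation is therefore $z_{i,\rho}$ with $\rho=|\pi|^{1/Nm_i}$. If $N\gg0$, then \eqref{eq-taylor} converges there for $|\xi|<|g|$ by assumption. It follows that
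\[
\|g^{|\alpha|}\partial^\alpha(v)/\alpha!\|\,\eta^{|\alpha|}\to0
\]
in the Banach module $M(B_N)$, for all $v$ and all $\eta<1$. This is the required convergence.
\end{proof}

\section{$G$-bundles}\label{sec-G}

Let $E$ again be arbitrary, and let $G$ be a reductive group over $E$. In this section we describe $\Bun_G((Z,D)^\natural)$. Recall that $\Bun_G(S)$ is the groupoid of exact, $E$-linear tensor functors $\Rep_E(G)\to\Bun_\FF(S)$, cf.\ \cite[Section III.1]{FS}. We let $\mathcal B(G)(Z,D)$ be the groupoid of exact, $E$-linear tensor functors $\Rep_E(G)\to\Isoc_{Z,D}$.

\begin{theorem}
For $(Z,D)$ as in Theorem~\ref{thm-main}, composition with $\cE_{Z,D}(-)$ is an equivalence
\[
\mathcal B(G)(Z,D)\to\Bun_G((Z,D)^\natural).
\]
\end{theorem}
\begin{proof}
The category $\Bun_\FF((Z,D)^\natural)$ is the limit of the $\Bun_\FF(S)$ over all $S\to(Z,D)^\natural$. A sequence in it is exact if and only if it is exact over each $S$. Hence $\Bun_G((Z,D)^\natural)$ is the groupoid of exact, $E$-linear tensor functors $\Rep_E(G)\to\Bun_\FF((Z,D)^\natural)$. The claim follows, since $\cE_{Z,D}(-)$ is an $E$-linear tensor equivalence which preserves and reflects exactness.
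\end{proof}

In particular, for a variety $Z$ the morphisms $Z^\natural\to\Bun_G$ are the convergent $F$-isocrystals with $G$-structure on $Z$. For the spectrum of an algebraically closed field we recover the Kottwitz category, as in \cite{An}.

\end{document}
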